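\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\title{Volumes of sub-Finsler balls and growth constants\\ of two-step nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

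\begin{abstract}
By Pansu's theorem, the ball of radius $m$ in a finitely generated nilpotent group has $(c+o(1))m^d$ elements, where $c$ is the volume of a polyhedral sub-Finsler ball. The set of all constants $c$ that occur in step two is determined: it is exactly the set of positive periods in the sense of Kontsevich and Zagier. Each of them occurs for the product of a discrete Heisenberg group and a free abelian group with a symmetric generating set. In particular, $\sqrt2$, $\pi$ and $\zeta(3)$ are growth constants. The constants of the groups $H_5(\Z)\times\Z^k$ already span all real periods over $\Q$.
\end{abstract}

\section{Introduction}

Let $\Omega=-\Omega$ be a convex polytope in $\R^D$ with rational vertices and $0\in\Int\Omega$, and let $\omega$ be a non-zero skew-symmetric form on $\R^D$ with rational coefficients. The time-optimal problem
\begin{equation}
\label{eq:system}
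	T\to\min,\qquad \dot\xi=u,\quad \dot z=\frac12\,\omega(\xi,u),\qquad u\in\Omega,
\end{equation}
defines a left-invariant sub-Finsler metric on the product $H_{2n+1}\times\R^k$ of a Heisenberg group and an abelian group. Here $2n$ is the rank of $\omega$ and $k=D-2n$. We denote the unit ball of this metric by $B(\omega,\Omega)\subset\R^{D+1}$.

A main reason to study such problems is the theory of groups of polynomial growth, which are virtually nilpotent by Gromov's theorem~\cite{Gromov}. Let $\Gamma$ be a nilpotent group with a finite generating set $S=S^{-1}$, and let $\beta(m)$ be the number of its elements of word length at most $m$. Pansu~\cite{Pansu} proved that the \emph{growth constant}
\[
	c(\Gamma,S)=\lim_{m\to\infty}\frac{\beta(m)}{m^d}\in(0,\infty)
\]
exists, $d$ being the degree of growth. He identified it with the volume of the unit ball of a sub-Finsler metric whose set of velocities is a rational polytope.

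Which numbers are growth constants? For abelian groups they are volumes of lattice polytopes multiplied by integers, so they are rational. We answer the question for groups of step two. Recall that a real number is a \emph{period}~\cite{KZ} if it is the value of an absolutely convergent integral of a rational function over a semialgebraic set, both defined over $\Q$.

\begin{thm}
\label{thm:main}
The following conditions on a real number $a$ are equivalent.
\begin{enumerate}
	\item $a=c(\Gamma,S)$ for a nilpotent group $\Gamma$ of step at most two and a finite symmetric generating set $S$.
	\item $a=c(\Gamma,S)$ for $\Gamma=H_{2n+1}(\Z)\times\Z^k$ with some $n,k$ and a finite symmetric generating set $S$.
	\item $a=\vol B(\omega,\Omega)$ for some problem~\eqref{eq:system}.
	\item $a$ is a positive period.
\end{enumerate}
\end{thm}

So there are Cayley graphs with $\beta(m)\sim\pi m^d$, and the same holds with $\pi$ replaced by $\log2$, by $\zeta(3)$, by $\frac{22}7-\pi$, or by any positive algebraic number. Another consequence is that a positive difference of two growth constants of step two is again such a constant. If linear combinations are allowed, then $n=2$ is enough.

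\begin{thm}
\label{thm:H5}
The growth constants of the groups $H_5(\Z)\times\Z^k$, $k\ge0$, span over $\Q$ the space of all real periods.
\end{thm}

For $D=2$ problem~\eqref{eq:system} was solved by Busemann~\cite{Busemann} and Berestovskii~\cite{Berestovskii}. Lokutsievskiy's convex trigonometry~\cite{Lok1} expresses its extremals, for an arbitrary convex $\Omega$, through two functions which are piecewise linear when $\Omega$ is a polygon. This method extends to special classes of sets $\Omega$ in higher Heisenberg groups~\cite{Lok2}. Polygonal balls in $H_3$ were described by Duchin and Mooney~\cite{DM}. All growth constants of $H_3(\Z)$ are rational, and so are all its growth series~\cite{DS}.

The closest result to ours is due to Stoll~\cite{Stoll1}. He discovered that the constant of $H_5(\Z)$ with the standard generators is transcendental; it equals $\frac{2009}{21870}+\frac{\log2}{32805}$. Breuillard~\cite[Appendix]{Breuillard} recomputed this number by dividing the available length between two copies of $H_3$ and using convexity, and we use the same idea. Duchin and Shapiro~\cite{DS} asked for which nilpotent groups the constant of the standard generators is transcendental. The implication $1\Rightarrow4$ in Theorem~\ref{thm:main} is a simple consequence of Stoll's bound on the number of switchings in step two~\cite{Stoll2}. The substance of the theorem is the implication $4\Rightarrow3$. Together with Theorem~\ref{thm:H5} it also shows a limit for explicit methods: a formula for the volume of the ball that covers all polytopes $\Omega$ has to contain all periods, even when $\omega$ has rank~4.

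The proof goes as follows. Sections~\ref{sec:volumes} and~\ref{sec:integrals} contain the general tools. In Section~\ref{sec:H5} we let the lengths of two planar curves be constrained by a polygon that depends on the abelian coordinates $y$. The volume $F(y)$ of the corresponding slice of the ball is computed in Section~\ref{sec:polygon} for polygons nearly inscribed in a circle. In Section~\ref{sec:subtraction} we show that every positive number in the $\Q$-span of $1$ and the moments of such functions $F$ is itself the volume of a ball. In Section~\ref{sec:discs} we show that this span contains all periods.

We do not estimate $n$ and $k$ in terms of $a$. We also leave open whether a group of step three or more can have a growth constant that is not a period.

\section{Volumes of sub-Finsler balls}
\label{sec:volumes}

Throughout the paper all polynomials, rational functions, affine maps, polytopes and semialgebraic sets are defined over $\Q$. A \emph{box} is a product of non-degenerate closed intervals with rational ends. The \emph{moments} of a function $\Phi$ on a bounded set $E$ are the numbers $\int_E\Phi g\,dy$, $g\in\Q[y]$. The moments of $E$ are those of the function $1$ on $E$. We write $a_+=\max(a,0)$.

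We use Pansu's theorem in the following form (see~\cite{Pansu} and~\cite[Section~1.2]{Breuillard}). Let $\Gamma$ be torsion-free of step at most two, and let $V_1\oplus V_2$ be the Lie algebra of its Malcev completion, where $V_2$ is the derived algebra and $V_1$ is a rational complement. Let $\Omega\subset V_1$ be the convex hull of the projection of $S$. Then $c(\Gamma,S)$ is the volume of the set attainable from the origin at time $1$ for the system
\begin{equation}
\label{eq:step2}
	\dot\xi=u,\quad\dot z=\frac12[\xi,u],\qquad u\in\Omega,
\end{equation}
the volume being normalized so that $\Gamma$ has covolume $1$. If $\Gamma$ has torsion, then its constant is the constant of the torsion-free quotient multiplied by the order of the torsion subgroup.

\begin{prop}
\label{prop:upper}
Every growth constant of a nilpotent group of step at most two is a period.
\end{prop}

\begin{proof}
We first bound the number of switchings (cf.~\cite{Stoll2}). Let $v_1,\ldots,v_N$ be the vertices of $\Omega$. Write a control as $u=\sum\lambda_i(s)v_i$ with measurable $\lambda_i\ge0$, $\sum\lambda_i=1$, and put $\mu_i=\lambda_i\,ds$. The end point of the trajectory of~\eqref{eq:step2} is determined by the masses of the measures $\mu_i$ and the numbers
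\[
	\iint\operatorname{sgn}(s'-s)\,d\mu_i(s)\,d\mu_j(s'),\qquad i\ne j.
\]
Only $N$ of these quantities involve a given $\mu_i$, and they are linear in it. By Carath\'eodory's theorem we can replace $\mu_1,\mu_2,\ldots$ one after another by measures with at most $N$ atoms, keeping all the quantities and avoiding the atoms chosen earlier. Reading the atoms in order, we get a control with the same end point and at most $N^2$ constant pieces, each at a vertex of $\Omega$. So the attainable set is a finite union of polynomial images of simplices. It is compact and semialgebraic by the Tarski--Seidenberg theorem. Finally, the covolume of $\Gamma$ is rational in rational coordinates.
\end{proof}

\begin{defn}
We denote by $\cC$ the set of the numbers $\vol B(\omega,\Omega)$ for all problems~\eqref{eq:system}.
\end{defn}

The ball $B(\omega,\Omega)$ is the compact set attainable at time $1$. The controls with a given $\xi(1)$ form a convex set, and the replacement of $u(s)$ by $u(1-s)$ changes the sign of $z(1)$. Hence
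\begin{equation}
\label{eq:height}
	B(\omega,\Omega)=\{(\xi,z):\ \xi\in\Omega,\ |z|\le V(\xi)\},
\end{equation}
where the \emph{height} $V(\xi)$ is the largest value of $z(1)$ for the given $\xi(1)=\xi$.

\begin{prop}
\label{prop:cone}
The set $\cC$ is closed under addition and under multiplication by positive rational numbers. It contains all positive rational numbers.
\end{prop}

\begin{proof}
Multiplying $\omega$ by $q>0$ multiplies the volume by $q$. The height for the pair $(\omega_1\oplus\omega_2,\Omega_1\times\Omega_2)$ is $V_1(\xi_1)+V_2(\xi_2)$, so the volume of its ball is
\[
	\vol\Omega_2\cdot\vol B(\omega_1,\Omega_1)+\vol\Omega_1\cdot\vol B(\omega_2,\Omega_2).
\]
The rational coefficients $\vol\Omega_i$ are removed by rescaling $\omega_1$ and $\omega_2$. The ball in $H_3$ for the square $|u_1|+|u_2|\le1$ has the rational volume $31/72$ (see~\cite{Breuillard}).
\end{proof}

\begin{prop}
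\label{prop:groups}
If $\omega$ has rank $2n$, then $\vol B(\omega,\Omega)=c(H_{2n+1}(\Z)\times\Z^k,S)$ for some $k$ and some finite symmetric generating set $S$.
\end{prop}

\begin{proof}
Call a symmetric polytope \emph{integral} if its vertices are integer points and it contains the standard basis vectors. We claim that each rational $q>0$ is the volume of an integral polytope. The polytope $\{w\in[-1,1]^4:|w_1+\dots+w_4|\le3\}$ has volume $191/12$. The cross-polytope of dimension $l=2^i$ has volume $2^l/l!=2/b$, where $b$ is the odd part of $l!$. The product of $j$ copies of the first polytope, the cross-polytope and the interval $[-m,m]$ has volume $4m\cdot191^j/(12^jb)$. If we choose $j$ large and then $i$ large, this equals $q$ for an integer $m$.

Now bring $\omega$ to the standard form by a rational linear map, and dilate $\Omega$ to make it integral. These operations multiply the volume of the ball by a rational number. We undo this by multiplying $\Omega$ by an integral polytope in additional abelian coordinates. In the standard lattice $H_{2n+1}(\Z)\times\Z^k$, which has covolume $1$, let $S$ consist of one lift of each integer point of the resulting polytope and of the inverses of these lifts. The lifts of the basis vectors generate the lattice, and Pansu's theorem gives the required constant.
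\end{proof}

\section{Integrals of piecewise-polynomial functions}
\label{sec:integrals}

We need the theorem of Bernstein~\cite{Bernstein} and Kashiwara~\cite{Kashiwara}. For a non-zero polynomial $P(y)$ there exist a differential operator $\mathcal D(s)$ with coefficients in $\Q[y,s]$ and a non-zero polynomial $b(s)$, all of whose roots are negative rational numbers, such that\footnote{For a given $b$ this identity is a linear system for the coefficients of $\mathcal D$. So if it is solvable over $\mathbb C$, then it is solvable over $\Q$.}
\[
	\mathcal D(s)P^{s+1}=b(s)P^s.
\]
By a \emph{chamber} of $P$ we mean a bounded connected component of the set $\{P\ne0\}$. In this section $\cV$ is an arbitrary $\Q$-linear subspace of $\R$.

\begin{prop}
\label{prop:BS}
For any polynomials $P\ne0$ and $g$ and any integer $K\ge0$ there is a polynomial $\tilde g$ such that $\int_Cg\,dy=\int_CP^K\tilde g\,dy$ for all chambers $C$ of $P$.
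\end{prop}

\begin{proof}
If $\operatorname{Re}s$ is large, then the function $|P|^sP\,\one_C$ has as many continuous derivatives as we need. Integration by parts gives
\[
	b(s)\int_C|P|^sg\,dy=\int_C|P|^sP\;\mathcal D(s)^*g\,dy,
\]
where the star denotes the formal adjoint. Both sides are holomorphic for $\operatorname{Re}s>0$ and continuous as $s\to+0$. So for all integers $s\ge0$ we have $\int_CP^sg\,dy=b(s)^{-1}\int_CP^{s+1}\mathcal D(s)^*g\,dy$. It remains to apply this for $s=0,\ldots,K-1$.
\end{proof}

\begin{corollary}
\label{cor:division}
Let $E$ be a bounded semialgebraic set and let $\theta\ne0$ be a polynomial. If the moments of $\theta$ on $E$ belong to $\cV$, then so do the moments of $E$.
\end{corollary}

\begin{proof}
Take $P\ne0$ that is divisible by $\theta$ and vanishes on $\partial E$. Up to a null set, $E$ is a finite union of chambers of $P$. Apply Proposition~\ref{prop:BS} with $K=1$.
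\end{proof}

\begin{prop}
\label{prop:pieces}
Suppose that a function $\Phi$ equals a polynomial $p_C$ of degree at most $n$ on each chamber $C$ of $P$ and vanishes outside the chambers. Let $L:\Q[y]\to\Q[y]$ be a $\Q$-linear map, and let $L\Phi$ be obtained from $\Phi$ by replacing each $p_C$ by $Lp_C$. Then for any polynomial $g$ there is a polynomial $\tilde g$ such that
\[
	\int(L\Phi)\,g\,dy=\int\Phi\,P^2\tilde g\,dy.
\]
\end{prop}

\begin{proof}
For a multi-index $\alpha$ with $|\alpha|\le n$ put
\[
	T_\alpha=\sum_{|\beta|\le n-|\alpha|}\frac{(-y)^\beta}{\alpha!\,\beta!}\,\partial^{\alpha+\beta}.
\]
By Taylor's formula $T_\alpha p_C$ is a constant, namely the coefficient of $y^\alpha$ in $p_C$. By Proposition~\ref{prop:BS} there are polynomials $g_\alpha$ with $\int_CL(y^\alpha)g\,dy=\int_CP^{n+2}g_\alpha\,dy$ for all $C$. Therefore
\[
	\int_C(Lp_C)\,g\,dy=\sum_\alpha\int_C(T_\alpha p_C)P^{n+2}g_\alpha\,dy
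	=\int_Cp_C\sum_\alpha T_\alpha^*(P^{n+2}g_\alpha)\,dy.
\]
There are no boundary terms, since $P^{n+2}\one_C$ is of class $C^{n+1}$. The last sum does not depend on $C$ and is divisible by $P^2$.
\end{proof}

The next statement allows us to pass from a set to its face.

\begin{prop}
\label{prop:face}
Let $U=\{q_1>0,\ldots,q_l>0\}\subset\R^{n+m}$ be a bounded set, where $q_i$ are polynomials. Let $(x,s):\R^{n+m}\to\R^n\times\R^m$ be a polynomial map that is injective on $U$, and suppose that its Jacobian $J$ is either positive on $U$ or negative on $U$. Put $Z=U\cap\{s=0\}$. If the moments of $U_+=U\cap\{s_1>0,\ldots,s_m>0\}$ belong to $\cV$, then so do the moments of $x(Z)\subset\R^n$.
\end{prop}

\begin{proof}
Put $P=Jq_1\cdots q_l$ and $G=P^{2m+1}g$, where $g\in\Q[y]$ is arbitrary. We use $(x,s)$ as coordinates on $U$. Each $\partial/\partial s_j$ is a polynomial vector field divided by $J$, so it maps $P^K\Q[y]$ into $P^{K-2}\Q[y]$ for $K\ge2$. Hence all derivatives of $G$ in $s$ of order at most $m$ are polynomials in $y$ divisible by $P$. They tend to zero at the boundary of the open set $(x,s)(U)$, and we extend them by zero outside this set. Integrating successively in $s_1,\ldots,s_m$, we get
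\[
	\int_{x(Z)}G\,dx=(-1)^m\int_{U_+}\frac{\partial^mG}{\partial s_1\cdots\partial s_m}\,|J|\,dy\in\cV.
\]

The image of $Z$ under the map $(x,P)$ is a semialgebraic subset of $\R^{n+1}$ of dimension at most $n$. So a non-trivial relation $\sum a_j(x)P^j=0$ with $a_j\in\Q[x]$ holds on $Z$. As $P$ has no zeros on $Z$, we may assume that $a_0\ne0$. Then $a_0(x)$ coincides on $Z$ with a polynomial divisible by $P$. Consequently the moments of $a_0^{2m+1}$ on $x(Z)$ belong to $\cV$, and Corollary~\ref{cor:division} applies.
\end{proof}

\section{The groups \texorpdfstring{$H_5\times\R^k$}{H5 x Rk}}
\label{sec:H5}

We start from the planar problem for the square. For $x=(x_1,x_2)\in\R^2$ put
\[
	\rho=\|x\|_1=|x_1|+|x_2|,\qquad v=4\max(|x_1|,|x_2|)-\rho.
\]
The map $x\mapsto(\rho,v)$ takes the Lebesgue measure to the measure $2\,d\rho\,dv$ on the sector $\rho\le v\le3\rho$. For $t\ge\rho$ let $A(x,t)$ be the largest value of $z=\frac12\int(x_1\,dx_2-x_2\,dx_1)$ over the curves from $0$ to $x$ of $\|\cdot\|_1$-length at most $t$. The optimal curves are arcs of squares, and the formula for the distance in~\cite[Section~6]{BLD} can be written as
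\begin{equation}
\label{eq:A}
	16A(x,t)=(t+\rho)^2-(v-t)_+^2-8|x_1x_2|.
\end{equation}
Thus
\begin{equation}
\label{eq:gamma}
	\gamma(x,t):=8\,\partial_tA(x,t)=\rho+\max(t,v).
\end{equation}
The function $\gamma$ is non-decreasing and $1$-Lipschitz in $t$. In particular, $A$ is increasing and convex in~$t$.

Now we take two planar curves and constrain the pair $t=(t_1,t_2)$ of their lengths.

\begin{defn}
A \emph{family} over a box $Y\subset\R^k$ consists of the polygons $\Pi(y)$, $y\in Y$, that are cut out of the quadrant $t_1,t_2\ge0$ by inequalities
\begin{equation}
\label{eq:polygon}
	t_2\le c_0(y),\qquad\kappa_it_1+t_2\le c_i(y)\quad(1\le i\le N),\qquad t_1\le c_{N+1}(y).
\end{equation}
Here $0<\kappa_1<\dots<\kappa_N$ are rational constants, and $c_i$ are affine functions that are positive on $Y$ and non-increasing in each $y_j$. For $x=(x',x'')\in\R^2\times\R^2$ we put $r=(r_1,r_2)=(\|x'\|_1,\|x''\|_1)$ and
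\begin{gather*}
	V(x,y)=\max\{A(x',t_1)+A(x'',t_2):\ t\in\Pi(y),\ t_1\ge r_1,\ t_2\ge r_2\},\\
	F(y)=\int_{\{x:\ r\in\Pi(y)\}}V(x,y)\,dx.
\end{gather*}
\end{defn}

A family can be restricted to a smaller box, and any box can be turned into the unit cube by an increasing affine change of each coordinate. On the unit cube we will use the function
\[
	\Lambda(y)=1+\sum_{j=1}^k(1-y_j).
\]

\begin{prop}
\label{prop:weights}
Let $g$ be a polynomial such that $g>0$ and $\partial g/\partial y_j<0$ for all $j$ on a box $Y'\subset Y$. Then $\int_{Y'}Fg\,dy$ is a finite sum of numbers $\vol B(\omega,\Omega)$ with $\omega$ of rank $4$. In particular, it belongs to~$\cC$.
\end{prop}

\begin{proof}
We may assume that $Y'=[0,1]^k$. Let $W$ be a polytope in the space of $(y,w)\in\R^k\times\R^l$ that is cut out of the positive orthant by the inequalities $y_j\le1$ and by other inequalities with non-negative coefficients and positive right-hand sides. Denote by $W_y$ its section over $y$. We write $|y|$ and $|w|$ for the vectors of absolute values. Put
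\[
	\Omega=\big\{(u',u'',\eta,\zeta)\in\R^2\times\R^2\times\R^k\times\R^l:\ (|\eta|,|\zeta|)\in W,\ \ (\|u'\|_1,\|u''\|_1)\in\Pi(|\eta|)\big\},
\]
and let $\omega$ be the sum of the area forms of the two planes. Each inequality that defines $\Omega$ bounds a non-negative combination of absolute values of the coordinates by a positive constant. So $\Omega$ is a symmetric convex polytope and $0\in\Int\Omega$.

Consider a trajectory with $\xi(1)=(x',x'',y,w)$. Integrating the inequalities, we see that $(|y|,|w|)\in W$ and that the pair of lengths of the two planar curves lies in $\Pi(|y|)$. Conversely, any such data are realized by constant $\eta$ and $\zeta$ and by curves run at constant speed. Hence the height in~\eqref{eq:height} equals $V(x,|y|)$, and
\begin{equation}
\label{eq:volW}
	\vol B(\omega,\Omega)=2^{k+l+1}\int_{[0,1]^k}F(y)\vol W_y\,dy.
\end{equation}

Denote by $\cW$ the set of non-negative rational combinations of the functions $\vol W_y$. It contains $1$. Let $\ell(y)=\sum a_jy_j$, where $a_j\ge0$ and $\sum a_j\le1$. The inequalities $\ell+w_i\le1$, $1\le i\le n$, show that $(1-\ell)^n\in\cW$. For $n\ge2$ the inequalities
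\[
	\ell+w_0\le1,\qquad w_0+w_1\le1,\qquad w_1+w_i\le1\quad(2\le i\le n-1)
\]
give
\[
	\vol W_y=\int_0^{1-\ell}\frac{1-w_0^{n-1}}{n-1}\,dw_0=\frac{n(1-\ell)-(1-\ell)^n}{n(n-1)}.
\]
Also $\Lambda-(1-\ell)=\sum(1-a_j)(1-y_j)+\sum a_j\in\cW$. So $n\Lambda\pm(1-\ell)^n\in\cW$ for all $n\ge1$. The polynomials $(1-\ell)^n$ span $\Q[y]$. Therefore for each polynomial $p$ we have
\begin{equation}
\label{eq:unit}
	M\Lambda+p\in\cW\quad\text{for all rational }M\ge M_0,
\end{equation}
where $M_0$ depends only on $k$ and on bounds for the degree and the coefficients of $p$.

Choose a rational $c>0$ with $g\ge c$ and $\partial_jg\le-c$ on the cube. Divide the cube into small cubes with side $\delta$. Parametrize a small cube with upper corner $b$ by the points $(b_j-\delta(1-y_j))_j$, $y\in[0,1]^k$. In this parametrization $g$ becomes
\[
	\Big[g(b)-c\delta+\delta\sum_j\big(|\partial_jg(b)|-c\big)(1-y_j)\Big]+\delta^2\Big[\frac c\delta\,\Lambda+p\Big],
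\]
where the degree and the coefficients of $p$ are bounded independently of $b$ and $\delta$. The first bracket is in $\cW$. By~\eqref{eq:unit} so is the second one if $\delta$ is small. It remains to apply~\eqref{eq:volW} to each small cube and to absorb the positive rational factors into $\omega$.
\end{proof}

\section{Computation of the function \texorpdfstring{$F$}{F} for nearly inscribed polygons}
\label{sec:polygon}

Number the lines that bound the half-planes~\eqref{eq:polygon} by $0,\ldots,N+1$. Let $p_i(y)$, $0\le i\le N$, be the intersection point of the lines $i$ and $i+1$. It is an affine function of $y$. Let $M_i$ be the midpoint of $[p_{i-1},p_i]$. A second index will denote a coordinate.

\begin{defn}
\label{def:admissible}
A family is \emph{admissible} if the following conditions hold for all $y\in Y$:
\begin{enumerate}
	\item[(a)] $p_{0,1}<p_{1,1}<\dots<p_{N,1}$;
	\item[(b)] $|\kappa_i-1|<\frac1{100}$ and $|p_i-(10,11)|<\frac1{100}$ for all $i$;
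	\item[(c)] $(M_{i+1,1}-M_{i,1})+\kappa_i(M_{i,2}-M_{i+1,2})<\frac{49}4(\kappa_{i+1}-\kappa_i)$ for $1\le i<N$.
\end{enumerate}
\end{defn}

By (a), the broken line $p_0p_1\ldots p_N$ is strictly concave, and it is the set of coordinatewise maximal points of $\Pi(y)$. The point $(10,11)$ is chosen near the diagonal but off it, so that the two planar problems do not change their regimes simultaneously. Condition (c) will hold for broken lines inscribed in the circle through $(10,11)$ with center $(-2,-1)$.

\begin{thm}
\label{thm:F}
For an admissible family we have $F=F_0+F_1$, where the moments of $F_0$ on every box in $Y$ are rational and
\begin{equation}
\label{eq:F1}
	F_1(y)=\int_R\ \max_{0\le i\le N}|p_i(y)+r|^2\ r_1r_2\,dr,\qquad R=[0,3]\times[0,\tfrac32].
\end{equation}
Moreover, there are a polynomial $h$ without zeros on $Y$ and a polynomial $P\ne0$ vanishing on $\partial Y$ such that $hF_1$ is a polynomial on each chamber of $P$ contained in $Y$.
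\end{thm}

\begin{proof}
Fix $x$ and $y$ with $r\in\Pi(y)$, and put $Q(t)=A(x',t_1)+A(x'',t_2)$. The function $Q$ increases in both variables. So $V$ is its maximum over the \emph{feasible arc}, that is, over the part of the broken line where $t_1\ge r_1$ and $t_2\ge r_2$. Since $Q$ is convex, the maximum is attained at a vertex or at an end of this arc. The feasible part of the edge $[p_{i-1},p_i]$ is given by $a\le t_1\le b$, where
\begin{equation}
\label{eq:ab}
	a=\max(p_{i-1,1},\,r_1),\qquad b=\min\big(p_{i,1},\,(c_i-r_2)/\kappa_i\big).
\end{equation}
If $a<b$, then by~\eqref{eq:gamma} the increment of $Q$ along it is
\[
	\Delta_i=\frac{b-a}8\,E_i,\qquad E_i=D_i'-\kappa_iD_i''.
\]
Here $D_i'$ is the mean of $\gamma(x',\cdot)$ over $[a,b]$, and $D_i''$ is the mean of $\gamma(x'',\cdot)$ over $[c_i-\kappa_ib,\,c_i-\kappa_ia]$. If $a\ge b$, we put $\Delta_i=0$. Let $Q_0$ be the value of $Q$ at the left end of the feasible arc, and let
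\[
	\Psi(x,y)=Q_0+\sum_{i=1}^N(\Delta_i)_+.
\]

\emph{Step 1: $V=\Psi$ if $r\notin R$.} It is enough to show that along the feasible arc a negative increment is never followed by a positive one.

Let $r_2\ge\frac32$. Suppose that the feasible parts of the edges $i$ and $i+1$ both have positive length. Then they meet at $p_i$. The means of a $1$-Lipschitz function over two adjacent intervals differ by at most the distance between the midpoints of the intervals. This distance does not increase when we pass from the whole edges to their feasible parts. Also $D_{i+1}''>\frac32+10.99>\frac{49}4$. So by (c)
\[
	E_{i+1}-E_i=(D'_{i+1}-D'_i)+\kappa_i(D''_i-D''_{i+1})-(\kappa_{i+1}-\kappa_i)D''_{i+1}<0.
\]

Now let $r_2\le\frac32$ and $r_1\ge3$. Since $v\le3\rho$, we have $\gamma(x'',t_2)=r_2+t_2<12.51$ on the broken line, while $\gamma(x',t_1)>12.99$. As $\kappa_i<1.01$, all $E_i$ are positive.

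\emph{Step 2: $\int(\Delta_i)_+\,dx$ is a polynomial in $y$.} Write $\kappa=\kappa_i$ and $c=c_i$. We split the domain of integration into four parts according to the terms that realize the maximum and the minimum in~\eqref{eq:ab}. In the first plane either $a=p_{i-1,1}$ and $x'$ runs over the set $r_1\le a$, or we take $a=r_1$ as an outer variable of integration and $x'$ runs over the curve $r_1=a$. In the second plane we have the same alternative for $b$, with the set $r_2\le c-\kappa b$ and the curve $r_2=c-\kappa b$.

Fix $a<b$ and consider one of the planes. Denote the corresponding interval $[a,b]$ or $[c-\kappa b,c-\kappa a]$ by $[t,t']$. The mean of $\gamma$ over it is $\rho+\psi(v)$, where
\[
	\psi(v)=
	\begin{cases}
		\frac12(t+t'), & v\le t,\\
		\frac12(t+t')+\frac12(t'-t)\lambda^2, & v=t+(t'-t)\lambda,\quad0\le\lambda\le1,\\
		v, & v\ge t'.
	\end{cases}
\]
Let $f=f^{[0]}$ be a continuous function, and let $f^{[1]}$ and $f^{[2]}$ be any successive primitives of $f$. Up to a rational factor, the integrals of $f(\rho+\psi(v))$ over the set $\rho\le t$ and over the curve $\rho=t$ are
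\begin{gather*}
	\cL_0f=\int_0^{3t}\Big[f^{[1]}\big(\psi(v)+\min(v,t)\big)-f^{[1]}\big(\psi(v)+v/3\big)\Big]dv,\\
	\cL_1f=\int_t^{3t}f\big(\psi(v)+t\big)\,dv.
\end{gather*}
On the intervals $[0,t]$ and $[t',3t]$ all the arguments are affine in $v$ with slopes $1$, $\frac13$ or $\frac43$. There we integrate once more and get values of primitives at the ends. On $[t,t']$ we pass to the variable $\lambda$. As a result, each of $\cL_0f$ and $\cL_1f$ is a finite sum of terms
\begin{equation}
\label{eq:terms}
	q(t,t')\int_0^1f^{[j]}\big(e(t,t',\lambda)\big)\,d\lambda,\qquad 0\le j\le2,
\end{equation}
where the polynomials $q$ and $e$ do not depend on $f$. The values of $e$ are the values of the above arguments at $v=0$, at $v\in[t,t']$ or at $v=3t$. If $t$ and $t'$ are within $\frac1{100}$ of a number $T$, then each $e$ stays within $\frac1{20}$ of one of the four numbers $T$, $\frac43T$, $2T$, $4T$.

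We apply this in both planes to the function $(s'-\kappa s'')_+$ of the two means $s'$ and $s''$. Its successive primitives in $s'$ and $s''$ can be taken to be rational multiples of the powers $(s'-\kappa s'')_+^n$. We have $T=10$ in the first plane and $T=11$ in the second one. The distance between the sets
\[
	\{10,\ \tfrac{40}3,\ 20,\ 40\}\qquad\text{and}\qquad\{11,\ \tfrac{44}3,\ 22,\ 44\}
\]
is $1$. By (b), for any two terms~\eqref{eq:terms} from different planes the expression $e'-\kappa e''$ stays within $0.6$ of a fixed difference of elements of these two sets. So its sign is constant, and $(e'-\kappa e'')_+^n$ is either a polynomial or zero. Hence the inner integral is a polynomial in $a$, $b$ and $c$. It remains to multiply it by $(b-a)/8$ and to integrate over those of the variables $a$, $b$ that are free, in the range $p_{i-1,1}\le a\le b\le p_{i,1}$. This gives a polynomial in $y$.

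\emph{Step 3: the decomposition.} The function $Q_0$ is a polynomial on each of finitely many polytopes that cover its domain in the space of $(x,y)$. If $r\in R$, then the whole broken line is feasible and $v\le3\rho<t$ in both planes. So $E_i$ is affine in $(r,y)$, and on the set $r\in R$ the function $\Psi$ is also polynomial on finitely many polytopes. On the same set~\eqref{eq:A} gives
\[
	16V=\max_i|p_i+r|^2-8|x_1'x_2'|-8|x_1''x_2''|.
\]
The image of the measure $dx$ under $x\mapsto r$ is $16r_1r_2\,dr$. By Step~1,
\[
	F-F_1=\int\Psi\,dx-\int_{\{r\in R\}}\Big(\Psi+\frac12|x_1'x_2'|+\frac12|x_1''x_2''|\Big)dx.
\]
The integral of a polynomial over a polytope is rational. Together with Step~2 this shows that $F_0=F-F_1$ has rational moments on every box.

\emph{Step 4: the form of $F_1$.} The part $R_i$ of $R$ where the maximum in~\eqref{eq:F1} is attained at $p_i$ is a convex polygon. It is bounded by sides of $R$ and by lines $|p_i+r|=|p_j+r|$. Let $h_0(y)$ be the product of all coordinates of the vectors $p_i-p_j$, $i\ne j$, and of the oriented areas of all triangles with three distinct vertices among the $p_i$. By (a), $h_0$ has no zeros on $Y$. For a fixed $i$, any two of the bounding lines, except for opposite sides of $R$, meet at a point whose coordinates are polynomials in $y$ divided by $h_0$. The signs of finitely many polynomials in $y$ determine which of these points belong to $R_i$ and how they are arranged, and hence determine a triangulation of $R_i$. Let $P$ be the product of all non-zero polynomials among them, over all $i$, and of the equations of the facets of $Y$. On a chamber of $P$ the signs are constant, so $F_1$ is a fixed polynomial in $y$ and the coordinates of the points. It remains to take for $h$ a large power of $h_0$.
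\end{proof}

\section{Subtraction of volumes}
\label{sec:subtraction}

Proposition~\ref{prop:cone} allows us to add volumes of balls. To use the integration by parts of Section~\ref{sec:integrals} we must also be able to subtract them.

\begin{defn}
We denote by $\cG$ the set of all $a\in\R$ such that $a-q\in\cC$ and $q'-a\in\cC$ for all rational numbers $q<a<q'$.
\end{defn}

By Proposition~\ref{prop:cone}, $\cG$ is a $\Q$-linear subspace of $\R$ that contains $\Q$. Taking $q=0$, we see that \emph{every positive element of $\cG$ belongs to $\cC$.}

\begin{thm}
\label{thm:good}
For any admissible family the moments of $F_1$ on $Y$ belong to $\cG$.
\end{thm}

\begin{proof}
We may assume that $Y=[0,1]^k$. By a \emph{weight} we mean a function $g$ that is a polynomial on each cube of some division of $Y$ into equal cubes; no continuity is required. Let $\|g\|$ be the largest value of $|g|$ and $|\partial_jg|$, $1\le j\le k$, on these closed cubes. Put $I(g)=\int_YFg\,dy$. If $\|g\|<1$, then $\Lambda\pm g$ is positive and has negative partial derivatives on each cube. So by Propositions~\ref{prop:weights} and~\ref{prop:cone}, for any rational $\eps>0$,
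\begin{equation}
\label{eq:domination}
	\|g\|<\eps\quad\Longrightarrow\quad\eps I(\Lambda)\pm I(g)\in\cC.
\end{equation}

We claim that for any polynomial $g$ and any $\eps>0$ there is a weight $g_\eps$ such that
\begin{equation}
\label{eq:small}
	\|g_\eps\|<\eps\qquad\text{and}\qquad I(g)-I(g_\eps)\in\Q.
\end{equation}
Take $h$ and $P$ from Theorem~\ref{thm:F}. The function $g/h$ is smooth on $Y$, so there is a polynomial $g_1$ with $\|g-hg_1\|<\eps/2$. By Proposition~\ref{prop:pieces}, applied to $\Phi=hF_1\one_Y$ and the identity map $L$, there is a polynomial $g_2$ with
\[
	\int_YF_1hg_1\,dy=\int_YF_1hP^2g_2\,dy.
\]
Divide $Y$ into small cubes, and let $X$ be the union of those that meet the set $\{P=0\}$. The polynomial $hP^2g_2$ vanishes on this set together with its gradient. So $\|hP^2g_2\one_X\|<\eps/2$ if the cubes are small enough. Put $g_\eps=g-hg_1+hP^2g_2\one_X$. Then $\|g_\eps\|<\eps$ and
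\[
	\int_YF_1(g-g_\eps)\,dy=\int_{Y\setminus X}hF_1P^2g_2\,dy.
\]
This number is rational, since $hF_1$ is a polynomial on each of the remaining cubes. The contribution of $F_0$ is rational by Theorem~\ref{thm:F}. This proves~\eqref{eq:small}.

We first use~\eqref{eq:small} for $g=\Lambda$ and $\eps=\frac12$. We get $I(\Lambda)=q+I(\Lambda_{1/2})$ with $q\in\Q$. By~\eqref{eq:domination},
\[
	M-I(\Lambda)=I(\Lambda)-2I(\Lambda_{1/2})\in\cC,\qquad\text{where}\quad M=2q\in\Q.
\]
Now let $g$ be any polynomial, let $\eps>0$ be rational, and put $q_\eps=I(g)-I(g_\eps)\in\Q$. Adding $\eps(M-I(\Lambda))$ to the two numbers $\eps I(\Lambda)\pm I(g_\eps)$, we obtain
\[
	I(g)-(q_\eps-\eps M)\in\cC\qquad\text{and}\qquad(q_\eps+\eps M)-I(g)\in\cC.
\]
The elements of $\cC$ are positive, so both rational numbers $q_\eps\pm\eps M$ tend to $I(g)$ as $\eps\to0$. Since we may add positive rational numbers to elements of $\cC$, it follows that $I(g)\in\cG$. Finally, $\int_YF_1g\,dy$ differs from $I(g)$ by a rational number.
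\end{proof}

\section{Intersections of discs and arbitrary periods}
\label{sec:discs}

In this section $\cV$ is a $\Q$-linear subspace of $\R$ that contains the moments of $F_1$ on $Y$ for all admissible families. We will prove that $\cV$ contains all real periods.

The function $F_1$ is an integral of the squared distance from the point $-r$ to the farthest vertex $p_i$. Three given vertices can be the farthest ones simultaneously only if the circle through them encloses all the other vertices. A mixed derivative of $F_1$ of order three detects this condition.

\begin{prop}
\label{prop:discs}
For each $m\ge1$ there is $\delta(m)>0$ with the following property. Let $Y$ be a box of any dimension and let $\varphi_1,\ldots,\varphi_m:Y\to\R^2$ be affine maps. Suppose that each set $\varphi_j(Y)$ lies within $\delta(m)$ of a rational point $e_j$ of the unit circle. Then $\cV$ contains the moments of the set
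\[
	K=\{y\in\Int Y:\ |\varphi_j(y)|<1,\ \ j=1,\ldots,m\}.
\]
\end{prop}

\begin{proof}
We may assume that $K$ is not empty.

\emph{Step 1: the family.} Let $r^*=(2,1)$, and let $\Sigma$ be the circle through $(10,11)$ with center $-r^*$. Rational points are dense in $\Sigma$. Put $N=2m+3$ and choose rational points $p_0^0,\ldots,p_N^0$ on $\Sigma$ with increasing first coordinates, so close to $(10,11)$ that (b) holds. The radius through the midpoint of a chord is orthogonal to the chord, that is, $M_{i,1}+2=\kappa_i(M_{i,2}+1)$. So the left-hand side of (c) equals $(M_{i+1,2}+1)(\kappa_{i+1}-\kappa_i)$, and (c) holds too. Now replace $p_2^0,p_4^0,\ldots,p_{2m+2}^0$ by nearby rational points strictly inside $\Sigma$, keeping strict concavity and (a)--(c). From now on the slopes $\kappa_i$ of this broken line are fixed. All these choices depend only on $m$.

We identify $\R^2$ with $\mathbb C$ and put
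\[
	p_{2j+1}(y)=-r^*+(p_{2j+1}^0+r^*)\,\varphi_j(y)/e_j,\qquad j=1,\ldots,m.
\]
This point lies strictly inside $\Sigma$ if and only if $|\varphi_j(y)|<1$. Move the lines $2j+1$ and $2j+2$ parallel to themselves so that they pass through it. This does not affect the lines $0$, $1$, $2$, $N$, $N+1$, nor the vertices $p_0$, $p_1$, $p_N$.

Next, introduce three more parameters $\sigma\in[0,\delta]^3$, where $\delta=\delta(m)$ is rational, and subtract $\sigma_1$, $\sigma_2$, $\sigma_3$ from $c_0$, $c_{N+1}$, $c_2$ respectively. Then $\sigma_1$ moves only $p_0$, along the line $1$. The parameter $\sigma_2$ moves only $p_N$, along the line $N$. The parameter $\sigma_3$ moves only $p_1$, along the line $1$, and $p_2$.

Finally, translate the whole broken line by $-\tau(y)(1,1)$. Here $\tau$ is the affine function that vanishes at the lower corner of $Y$ and has the derivatives $\partial_j\tau=\max_i|\partial_jc_i|$. After this translation all $c_i$ are non-increasing in all parameters. The function $\tau$ is bounded by the sum of the oscillations on $Y$ of the functions $c_i$ before the translation. So the displacement of every vertex from its position $p_i^0$ is $O(\delta)$, with a constant that depends only on $m$.

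Let $-r^\circ$ be the center of the circle through $p_0$, $p_1$, $p_N$, and let $s^\circ$ be its squared radius. If $\delta(m)$ is small, then we have an admissible family over the box $\tilde Y=[0,\delta]^3\times Y$, the point $r^\circ$ lies in $\Int R$, and the vertices $p_2,p_4,\ldots,p_{2m+2}$ lie strictly inside this circle. The vertex $p_{2j+1}$ lies strictly inside it if and only if $f_j(\sigma,y)>0$, where the polynomial $f_j$ is the usual determinant that tests whether four points are concyclic, taken with the appropriate sign. The condition is invariant under translations, so $f_j(0,y)>0$ if and only if $|\varphi_j(y)|<1$. Put
\[
	\tilde K=\{(\sigma,y)\in\Int\tilde Y:\ f_j(\sigma,y)>0,\ \ j=1,\ldots,m\}.
\]

\emph{Step 2: the derivative.} We claim that
\begin{equation}
\label{eq:third}
	\frac{\partial^3F_1}{\partial\sigma_1\,\partial\sigma_2\,\partial\sigma_3}=\Theta\,\one_{\tilde K}\quad\text{a.e.\ on }\tilde Y,
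\end{equation}
where $\Theta$ is a non-zero rational function. Fix $y$ and put
\begin{gather*}
	a_1=|p_0+r|^2,\qquad a_2=|p_N+r|^2,\qquad a_3=\max\big(|p_1+r|^2,|p_2+r|^2\big),\\
	a_4=\max_{3\le i\le N-1}|p_i+r|^2.
\end{gather*}
For $i\le3$ the function $a_i$ depends only on $r$ and $\sigma_i$, while $a_4$ does not depend on $\sigma$. We have
\[
	F_1=\int_R\int_0^\infty\Big(1-\prod_{i=1}^4\one_{\{a_i<s\}}\Big)\,r_1r_2\,ds\,dr.
\]
Let $a_i^\eps$ be obtained from $a_i$ by adding $\eps$ to $\sigma_i$. Then the mixed difference of $F_1$ in $\sigma_1,\sigma_2,\sigma_3$ with step $\eps$ equals
\begin{equation}
\label{eq:difference}
	-\int_R\int_0^\infty\one_{\{a_4<s\}}\prod_{i=1}^3\big(\one_{\{a_i^\eps<s\}}-\one_{\{a_i<s\}}\big)\,r_1r_2\,ds\,dr.
\end{equation}
On the support of the integrand we have $s-a_i=O(\eps)$ for $i=1,2,3$.

The system $a_1=a_2=a_3=s$ has the unique solution $(r^\circ,s^\circ)$. Indeed, $p_1$ and $p_2$ lie on the same side of the chord $p_0p_N$. So along the line $a_1=a_2$ the affine functions $|p_1+r|^2-a_1$ and $|p_2+r|^2-a_1$ have non-zero slopes of the same sign, and $a_3-a_1$ is strictly monotone. It vanishes at $r^\circ$ because $p_2$ is strictly inside the circle. For the same reason $a_3=|p_1+r|^2$ near $r^\circ$.

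Thus the support shrinks to the point $(r^\circ,s^\circ)$ as $\eps\to0$. Since $p_0$, $p_1$, $p_N$ are not collinear, the functions $b_i=s-a_i(r)$, $i=1,2,3$, are coordinates near this point. Let $J$ be their Jacobian there. In these coordinates the $i$th factor of the product in~\eqref{eq:difference} is non-zero exactly when $b_i$ lies between $0$ and $a_i^\eps-a_i=\eps(\partial_{\sigma_i}a_i(r^\circ)+o(1))$, and its sign is opposite to the sign of $a_i^\eps-a_i$. If $a_4(r^\circ)\ne s^\circ$, then after division by $\eps^3$ the expression~\eqref{eq:difference} tends to
\[
	\Theta\,\one_{\{a_4(r^\circ)<s^\circ\}},\qquad\text{where}\quad
	\Theta=\frac{r_1^\circ r_2^\circ}{|J|}\prod_{i=1}^3\partial_{\sigma_i}a_i(r^\circ).
\]
The Jacobian $J$ has constant sign on $\tilde Y$, so $\Theta$ is a rational function. The line $1$ contains the chord $p_0p_1$, and the line $N$ contains the interior point $p_{N-1}$ of the disc. So neither line is tangent to the circle, and all three derivatives $\partial_{\sigma_i}a_i(r^\circ)$ are non-zero. The inequality $a_4(r^\circ)<s^\circ$ says that all $f_j$ are positive, and the equality holds only on a null set. By Theorem~\ref{thm:F}, $F_1$ is smooth outside a hypersurface. This proves~\eqref{eq:third}.

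\emph{Step 3: the moments.} Apply Proposition~\ref{prop:pieces} to $\Phi=hF_1\one_{\tilde Y}$ and the map $Lp=h^4\,\partial_{\sigma_1}\partial_{\sigma_2}\partial_{\sigma_3}(p/h)$. By~\eqref{eq:third}, the moments of $h^4\Theta$ on $\tilde K$ are moments of $F_1$, so they belong to $\cV$. Multiplying by the denominator of $\Theta$ and using Corollary~\ref{cor:division}, we see that the moments of $\tilde K$ belong to $\cV$. It remains to apply Proposition~\ref{prop:face} with $x=y$, $s=\sigma$ and
\[
	U=\{(\sigma,y)\in(-\delta,\delta)^3\times\Int Y:\ f_j(\sigma,y)>0,\ \ j=1,\ldots,m\}.\qedhere
\]
\end{proof}

The equations $|\varphi_j(y)|=1$ can be viewed as a system of bars of unit length with linear relations between them. Such systems can compute polynomials. We obtain squares from reciprocals, as in the proof of Kempe's theorem on linkages given by Kapovich and Millson~\cite{KM}. We need a version with rational coefficients and arbitrarily small motions.

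\begin{defn}
A \emph{$\delta$-linkage with $m$ bars} over a box $X\subset\R^n$ consists of a box $Y=X\times X'$ with coordinates $y=(x,w)\in\R^n\times\R^m$ and affine maps $\varphi_1,\ldots,\varphi_m:Y\to\R^2$ such that, with $s_j=1-|\varphi_j|^2$,
\begin{enumerate}
	\item each $\varphi_j(Y)$ lies within $\delta$ of a rational point of the unit circle;
	\item the map $(x,s)$ is injective on $Y$ and its Jacobian has no zeros there;
	\item for each $x\in X$ there is a point $w(x)\in\Int X'$ with $s(x,w(x))=0$.
\end{enumerate}
The linkage \emph{computes} a function $f$ on $X$ if $f(x)=\ell(x,w(x))$ for an affine function $\ell$.
\end{defn}

\begin{prop}
\label{prop:linkage}
For any box $X$ and any finite set of polynomials there is $m$ such that, for every $\delta>0$, some $\delta$-linkage with $m$ bars over $X$ computes all these polynomials.
\end{prop}

\begin{proof}
The linkage without bars computes the affine functions. Suppose that a $\delta$-linkage is given and that $a$ is an affine function on its box $Y$. Introduce two new coordinates $b,c$ and two new bars
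\[
	\varphi'=\tfrac23\,(a-b,\ c),\qquad\varphi''=\tfrac25\,(a+b,\ c).
\]
The equations $|\varphi'|=|\varphi''|=1$ imply $4ab=\frac{25}4-\frac94$, that is, $b=1/a$. At $(a,b,c)=(1,1,\frac32)$ the new bars take the values $(0,1)$ and $(\frac45,\frac35)$, and the differential of $(|\varphi'|^2,|\varphi''|^2)$ with respect to $(b,c)$ is invertible. Let $(b,c)$ run over a sufficiently small square with center $(1,\frac32)$. By the inverse function theorem with a parameter, there is $\eps>0$, depending only on $\delta$ and on this square, such that we again get a $\delta$-linkage provided that $|a-1|<\eps$ on $Y$. Condition 2 is preserved because the new map $(x,s)$ is block triangular. The new linkage computes $1/a$.

Now let $\ell$ be any affine function on $Y$, and let $\lambda>0$ be rational. Apply the construction to $a=1+\lambda\ell$ and to $a=1-\lambda\ell$, and denote the new coordinates $b$ by $b_+$ and $b_-$. Then apply it a third time, to $a=\frac12(b_++b_-)$. The smallness conditions can be met: we first choose the third square, then the first two squares, and then $\lambda$. The result computes
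\[
	\Big[\frac12\Big(\frac1{1+\lambda\ell}+\frac1{1-\lambda\ell}\Big)\Big]^{-1}=1-\lambda^2\ell^2.
\]
So six additional bars suffice to square a computed function, whatever $\delta$ is. Products are linear combinations of squares, and the proposition follows.
\end{proof}

\begin{thm}
\label{thm:span}
The space $\cV$ contains all real periods.
\end{thm}

\begin{proof}
By the theorem of Viu-Sos~\cite[Theorem~1.1]{ViuSos}, each non-zero real period is, up to sign, the volume of a compact semialgebraic set.\footnote{In~\cite{ViuSos} the coefficients are real algebraic numbers. By the Tarski--Seidenberg theorem such a set can also be defined with rational coefficients.} Up to a null set, such a set is a finite disjoint union of sets
\[
	E=\{x\in\Int X:\ q_1(x)>0,\ldots,q_l(x)>0\},
\]
where $X$ is a box, $l\ge1$, and $q_i$ are polynomials. So it is enough to prove that $\vol E\in\cV$.

Take $m$ from Proposition~\ref{prop:linkage} for the polynomials $q_i$, and take $\delta=\delta(m+l)$ from Proposition~\ref{prop:discs}. Choose a $\delta$-linkage that computes each $q_i$ by means of an affine function $\ell_i$. For a small rational $\lambda>0$ the map $y\mapsto(0,1-\lambda\ell_i(y))$ sends $Y$ into the $\delta$-neighborhood of $(0,1)$, and its value lies in the open unit disc exactly when $\ell_i(y)>0$. Apply Proposition~\ref{prop:discs} to these $l$ maps together with the $m$ bars. We find that $\cV$ contains the moments of $U\cap\{s_1>0,\ldots,s_m>0\}$, where
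\[
	U=\{y\in\Int Y:\ \ell_1(y)>0,\ldots,\ell_l(y)>0\}.
\]
The projection of $U\cap\{s=0\}$ to the space of $x$ is $E$. By Proposition~\ref{prop:face}, $\vol E\in\cV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication $3\Rightarrow2$ is Proposition~\ref{prop:groups}, the implication $2\Rightarrow1$ is trivial, and $1\Rightarrow4$ is Proposition~\ref{prop:upper}. By Theorem~\ref{thm:good} we may apply Theorem~\ref{thm:span} to $\cV=\cG$. So every real period belongs to $\cG$, and every positive period belongs to $\cC$. This is the implication $4\Rightarrow3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H5}]
Let $\cV$ be the span in question. By Proposition~\ref{prop:upper} it consists of periods. By Proposition~\ref{prop:groups} it contains $\vol B(\omega,\Omega)$ for all $\omega$ of rank $4$. The product of two squares gives a rational volume (see the proof of Proposition~\ref{prop:cone}), so $\Q\subset\cV$. Consider an admissible family over the unit cube. Any polynomial $g$ is the difference of the polynomials $M\Lambda+g$ and $M\Lambda$, which satisfy the hypotheses of Proposition~\ref{prop:weights} for a large integer $M$. So the moments of $F$ belong to $\cV$. By Theorem~\ref{thm:F} so do the moments of $F_1$, and Theorem~\ref{thm:span} applies.
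\end{proof}

\end{document}
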